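\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ad}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Ai}{\operatorname{Ai}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The exact stability rate of the multifrequency inverse obstacle problem with one incident direction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how accurately a convex sound-soft obstacle in the plane, including its shadow side, can be recovered from far field patterns for one incident direction and wavenumbers up to $k_h$. For boundaries of class $C^s$, $s\ge5$, with positive curvature and for the noise level $\delta$, we first prove that the error in the Hausdorff distance is at most $C\min\{k_h,\log^3(1/\delta)\}^{-s}$. We then show that this rate is exact whenever $k_h\ge\log(1/\delta)$. Thus the resolution grows linearly with the frequency until the latter reaches the cube of $\log(1/\delta)$, and no further bandwidth improves it. If the opposite incident direction is added, the error is at most $C(\delta+k_h^{-s})$. The estimates hold for the nonlinear problem and require no closeness of the obstacles.
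\end{abstract}

\textbf{AMS classification codes:} 35R30, 35P25, 78A45, 78A46.

\section{Introduction}

Let $D\subset\R^2$ be a sound-soft obstacle and let $u^i(x)=e^{ikx\cdot\theta}$ be a plane wave with wavenumber $k$ and direction $\theta\in\mathbb S^1$. The total field $u=u^i+u^s$ solves
\begin{equation}\label{bvp}
\Delta u+k^2u=0\ \text{ in }\R^2\setminus\bar D,\qquad u=0\ \text{ on }\partial D,\qquad
\lim_{|x|\to\infty}|x|^{1/2}(\partial_{|x|}u^s-iku^s)=0 .
\end{equation}
Its far field pattern is defined by $u^s(x)=|x|^{-1/2}e^{ik|x|}u^\infty(x/|x|,k)+O(|x|^{-3/2})$. Our question is \textit{how accurately $D$ is determined by $u^\infty(\cdot,k)$, known up to an error $\delta$, for \textbf{one} direction $\theta$ and for wavenumbers $k$ in $[k_l,k_h]$}.

We begin with what is known. A band of wavenumbers determines $D$, and so does one sufficiently small wavenumber \cite{Ramm,CS}. At a fixed wavenumber there are stability estimates of log-log and of log type \cite{IsakovBook,SS}, and the problem is exponentially unstable \cite{DR}, see also \cite{KRS}. Higher frequencies are expected to improve the stability. This has been proved for the recovery of the near field from the far field \cite{Isakov,RS} and for the one-dimensional medium problem \cite{BT}. Isakov \cite{Isakov} singled out convex obstacles under plane wave incidence as a much harder case, unclear even after linearization at a sphere. For such obstacles, Sini and Th\`anh \cite{ST12} obtained an asymptotic H\"older estimate on the illuminated part of the boundary. Identification results based on the reflected wave \cite{Majda,LLS,LL} likewise use only illuminated points.

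The question matters for algorithms which proceed from low to high frequencies \cite{Chen,BG,ST12,ST}. Sini and Th\`anh \cite{ST} proved convergence rates of recursive Newton methods towards an \textit{observable shape}, that is, a shape with finitely many modes which fits the data. How far such a shape is from the true one was left as a stability problem, and so were lower bounds for the singular values entering their estimates. Their computations recover the illuminated side well and miss the details of the shadow. To our knowledge, no estimate showing a gain from high frequencies in the shadow has been available.

We answer the question for convex obstacles with a priori bounds on the $C^s$ norm and on the curvature. Put $L=\log(1/\delta)$.
\begin{itemize}
\item First, we prove that two obstacles whose data differ by at most $\delta$ satisfy
\begin{equation}\label{law}
d_H(D_1,D_2)\le C\min\{k_h,L^3\}^{-s},
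\end{equation}
where $d_H$ is the Hausdorff distance, see Theorem \ref{th:one}. With the two directions $\pm\theta$ the bound becomes $C(\delta+k_h^{-s})$, see Theorem \ref{th:two}.
\item Second, we prove that \eqref{law} is attained, up to the constant, for every $\delta$ and every $k_h\ge L$, see Theorem \ref{th:low}. For $k_h\ge L^3$ it is attained by two obstacles which differ only on a prescribed arc of the shadow. In particular, H\"older stability fails even if all wavenumbers $k\ge k_l$ are measured.
\end{itemize}

The exponent $3$ has a simple origin. A detail of length $1/m$ is seen by wavenumbers $k\gtrsim m$. Such waves enter the shadow only by creeping along the boundary, which attenuates them by $\exp(-ck^{1/3})$. The detail is therefore above the noise when $m\lesssim L^3$. The difficulty is that this exponentially weak signal must be separated, in a nonlinear problem, from the much stronger signals of the rest of the boundary. We do so with a focused test wave whose tail decays at exactly the rate at which the illumination grows towards the light.

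The necessary forward estimates are proved in section \ref{sec:forward}. The form of the field in the shadow is due to Fock \cite{Fock} and Keller \cite{Keller}. Rigorous results for smooth obstacles were given in \cite{Fil,ZF,MT,HL}, and we borrow the complex scaling with angle $\pi/3$ from Harg\'e and Lebeau \cite{HL}, see also \cite{SZ}. We give full proofs because we need small \emph{relative} errors, uniformly on a class of finite smoothness. Section \ref{sec:stab} contains the stability estimates and section \ref{sec:opt} their optimality.

\section{The total field on the boundary at high frequencies}\label{sec:forward}

Let $\T=\R/2\pi\mathbb Z$, $\nu(\vp)=(\cos\vp,\sin\vp)$ and $\tau=\nu'$. We describe a convex obstacle by its support function $p(\vp)=\sup_{x\in D}x\cdot\nu(\vp)$. The boundary point with normal $\nu$ is $\gamma=p\nu+p'\tau$, and $\gamma'=\rho\tau$, where $\rho=p+p''$ is the radius of curvature. Moreover $d_H(D_1,D_2)=\|p_1-p_2\|_\infty$. We fix an integer $s\ge5$ and numbers $M\ge2$, $k_l>0$. The admissible set is the convex set
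\[
\ad=\{p\in C^s(\T):\ \max_{n\le s}\|p^{(n)}\|_\infty\le M,\ \ p+p''\ge1/M\}.
\]
Unless stated otherwise, constants depend only on $s,M,k_l$. We write $a\lesssim b$ for $a\le Cb$, $a\asymp b$ for $a\lesssim b\lesssim a$, and $\langle X\rangle=1+|X|$.

In this section $p\in\ad$, $k$ is large and $\e=k^{-1/3}$. Let $-a_1>-a_2>\cdots$ be the zeros of the Airy function $\Ai$, and put
\[
\lambda=\tfrac{\sqrt3}2a_1,\qquad\mu(\vp)=\lambda\,(k\rho(\vp)/2)^{1/3}.
\]
We denote by $d$ the distance on $\T$ for the length element $\mu\,d\vp$. Thus $d(\vp,\vp')\asymp|\vp-\vp'|/\e$ and $d\lesssim k^{1/3}$. We split $\T$ into intervals $I$, called cells, of lengths between $\e$ and $2\e$.

\subsection{Complex scaling and weighted estimates}

In the coordinates $x=\gamma(\vp)+y\nu(\vp)$, with $r=\rho+y$, we have
\[
P:=r(\Delta+k^2)=\partial_\vp r^{-1}\partial_\vp+\partial_yr\partial_y+k^2r .
\]
We consider $P$ on the complex segment $y=\zeta t$, $\zeta=e^{i\pi/3}$, that is, on the cylinder $\mathcal C=\T\times(0,1)\ni(\vp,t)$ with $\partial_y=\zeta^{-1}\partial_t$. We fix a smooth function $\chi(t)$ equal to $1$ for $t\le1/2$ and to $0$ near $t=1$, and set
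\[
E(U)=\int_0^1\big(|U_t|^2+\e^2|U_\vp|^2+(\e^{-4}+k^2t)|U|^2\big)dt .
\]
In the first lemma it is essential that the coefficient of $d$ is exactly $1$.

\begin{lemma}\label{le:energy}
For $F\in L^2(\mathcal C)$ the equation $PU=F$ has a unique solution $U\in H^1_0(\mathcal C)$, and for every cell $I$
\[
\Big(\int_IE(U)\,d\vp\Big)^{1/2}\lesssim\sum_{I'}e^{-d(I,I')}\|tF\|_{L^2(I'\times(0,1))}.
\]
\end{lemma}

\begin{proof}
Let $\psi(\vp)$ be Lipschitz with $\vartheta:=1-|\psi'|/\mu\ge0$. Put $V=e^\psi U$ and $\beta=\mu/(k\rho)\asymp\e^2$. Multiply $PU$ by $-(i+\beta)re^\psi\bar V$ and integrate by parts. The result is
\[
\int_{\mathcal C}(i+\beta)\Big[|V_\vp|^2+2i\psi'\Im(V_\vp\bar V)-\psi'^2|V|^2+\zeta^{-2}r^2|V_t|^2-k^2r^2|V|^2\Big],
\]
plus the integral of $O((|V_\vp|+|V_t|+\e^{-1}|V|)|V|)$, which is $O(\e)\int E(V)d\vp$. We have
\[
-\Im(\zeta^{-2}r^2)\ge\tfrac{\sqrt3}2\rho^2,\qquad\Im r^2\ge\sqrt3\rho t,\qquad\Re r^2=\rho^2+O(t).
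\]
Up to another error $O(\e)\int E(V)d\vp$, the real part is therefore at least the integral over $\T$ of
\begin{equation}\label{slice}
\mathfrak a+\int_0^1\big(\beta|V_\vp|^2-k\rho\mu|V|^2-2|\psi'||V_\vp||V|\big)dt,\qquad
\mathfrak a=\tfrac{\sqrt3}2\int_0^1(\rho^2|V_t|^2+2\rho k^2t|V|^2)dt .
\end{equation}
The lowest Dirichlet eigenvalue of $-\partial_t^2+ct$ on $(0,\infty)$ is $a_1c^{2/3}$. Hence $\mathfrak a\ge2k\rho\mu\int|V|^2dt$. Also $2|\psi'||V_\vp||V|\le(1-\vartheta)(\beta|V_\vp|^2+k\rho\mu|V|^2)$. So \eqref{slice} is at least $\vartheta(\mathfrak a/2+\beta\int|V_\vp|^2dt)\gtrsim\vartheta E(V)$. If $\vartheta\ge C_0\e$ with $C_0$ large, the errors are absorbed, and
\begin{equation}\label{coer}
\int_\T\vartheta E(V)\,d\vp\lesssim\Big|\int_{\mathcal C}(i+\beta)re^\psi\bar V\,PU\Big| .
\end{equation}
For $\psi=0$ this gives existence and uniqueness by the Lax--Milgram lemma.

By linearity we may now assume that $F$ is supported over one cell $I'$. Let $\psi$ be $1-C_0\e$ times the distance from $I'$ for the length element which is $\mu\,d\vp$ outside $I\cup I'$ and zero on $I\cup I'$. Then $\vartheta\ge C_0\e$ everywhere, $\vartheta=1$ on $I\cup I'$, and $\psi=0$ on $I'$. Since $\e d\lesssim1$, we have $\psi\ge d(I,I')-C$ on $I$. By Hardy's inequality the right side of \eqref{coer} is $\lesssim\|tF\|_{L^2}(\int_{I'}E(V))^{1/2}$. The estimate follows.
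\end{proof}

Let $\Lambda b$ be the normal derivative on $\partial D$ of the radiating solution with boundary value $b$. The next lemma computes $\Lambda b$ pointwise from any approximate solution on $\mathcal C$.

\begin{lemma}\label{le:point}
Let $Z\in C^2(\bar{\mathcal C})$ with $Z(\cdot,0)=b$ and $Z(\cdot,1)=0$. Let $k^{2/3}\le\eta\le k$, and assume that $|PZ|\le B_I\eta^2(1+\eta t)^{-2}$ on $I\times(0,1)$ for each cell $I$. Then
\begin{equation}\label{point}
|\Lambda b(\vp)-Z_y(\vp,0)|\lesssim\sum_IB_I\big(\eta\,e^{-2d(\vp,I)}+k^{1/3}\eta^{1/2}e^{-d(\vp,I)}\big)+e^{-ck}\|Z\|_{C^1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi=\frac i4H_0^{(1)}(kR)$ be the fundamental solution. For the points $\gamma(\vp)+y\nu(\vp)$ and $\gamma(\vp_0)$,
\[
R^2=|\gamma(\vp)-\gamma(\vp_0)|^2+2y\,\nu(\vp)\cdot(\gamma(\vp)-\gamma(\vp_0))+y^2 .
\]
By convexity the coefficient of $y$ is nonnegative. Write $\sigma=\vp-\vp_0$. For $0\le\arg y\le\pi/3$ we obtain $0\le\arg R\le\pi/3$ and $|R|\asymp|\sigma|+|y|$. For $y=\zeta t$ we also obtain $\Im R\gtrsim t^2/|R|$.

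Green's formula therefore extends the radiating solution $w$ with boundary value $b$ holomorphically in $y$ to this sector, and $Pw=0$. The extension is $C^1$ up to $y=0$, with the same Cauchy data. To see this, subtract from $w$ in Green's formula an entire solution with the same value and gradient at $\gamma(\vp)$. This does not change the integral. The two densities become $O(|\sigma|^{3/2})$ and $O(|\sigma|^{1/2})$, so the integral and its gradient have limits as $y\to0$ which do not depend on the direction. For $t\ge1/2$ the same formula gives $|w|+|w_t|\lesssim e^{-ck}(\|b\|_\infty+\|\Lambda b\|_\infty)$.

Put $U=\chi w-Z\in H^1_0(\mathcal C)$ and $u_1=U_y(\cdot,0)=\Lambda b-Z_y(\cdot,0)$. Then $PU=-PZ+O(e^{-ck}\mathcal N)$ with $\mathcal N=\|Z\|_{C^1}+\|u_1\|_\infty$. Let $\mathcal B(\vp)$ be the sum in \eqref{point} plus $e^{-ck}\mathcal N$, with $c$ small. Since $\|tPZ\|_{L^2(I\times(0,1))}\lesssim B_I\e^{1/2}\eta^{1/2}$, Lemma \ref{le:energy} gives
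\begin{equation}\label{loc}
k^{1/2}\Big(\int_{|\sigma|<\e}E(U)\,d\vp\Big)^{1/2}\lesssim\mathcal B(\vp_0).
\end{equation}

Let $K(\vp,t)$ be the derivative of $\Phi$ in the direction $\nu(\vp_0)$ with respect to the point $\gamma(\vp_0)$. Then $PK=0$ away from $(\vp_0,0)$, and
\[
|K|\lesssim(t+\sigma^2)|R|^{-2}(1+k|R|)^{1/2}e^{-ckt^2/|R|}.
\]
Fix a small $\kappa>0$. Let $\tilde\chi$ be a cut-off for the box $|\sigma|<\kappa\e$, $t<\e^2$, equal to $1$ on the box of half the size. The bound for $K$ implies
\[
\int_{|\sigma|<\e}|K|\,d\vp\lesssim1\ \ (t\le\e^2),\qquad\int_{|\sigma|<\kappa\e}|K(\cdot,0)|\,d\vp\lesssim\kappa,\qquad|K|\le C_\kappa\e^{-1}\text{ on }\operatorname{supp}\nabla\tilde\chi .
\]
Apply Green's identity to $K$ and $\tilde\chi U$ on $\mathcal C$, with a small neighborhood of $(\vp_0,0)$ removed. There $K\sim y/(2\pi(\ell^2+y^2))$, where $\ell$ is the arc length. The integral of this function over $\ell\in\R$ is $1/2$ whenever $\Re y>0$. So the singularity contributes $u_1(\vp_0)/2$, as it does for real $y$. Hence
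\[
|u_1(\vp_0)|\lesssim\int_{t=0}|K\tilde\chi u_1|\,d\vp+\int_{\mathcal C}|K\tilde\chi PU|+\int_{\mathcal C}|K\,[P,\tilde\chi]U| .
\]
The second term is $\lesssim\int_0^1\sup_{|\sigma|<\e}|PU|\,dt\lesssim\mathcal B(\vp_0)$. In the third, $|[P,\tilde\chi]U|\le C_\kappa\e^{-2}(\e|U_\vp|+|U_t|+\e^{-2}|U|)$ on a set of area at most $2\e^3$. By \eqref{loc} this term is at most $C_\kappa\mathcal B(\vp_0)$. Thus
\[
|u_1(\vp_0)|\le C\kappa\sup_{|\sigma|<\e}|u_1|+C_\kappa\mathcal B(\vp_0).
\]
The function $\mathcal B$ changes by a bounded factor over a distance $\e$. Dividing by $\mathcal B$, taking the supremum and choosing $\kappa$ small, we get $|u_1|\lesssim\mathcal B$. Finally, the term $e^{-ck}\|u_1\|_\infty$ is absorbed, because $\max\mathcal B\le e^{Ck^{1/3}}\min\mathcal B$.
\end{proof}

Taking $Z=\chi be^{-kt}$, we obtain in particular the rough bound
\begin{equation}\label{rough}
\|\Lambda b\|_\infty\lesssim k^C\|b\|_{C^2}.
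\end{equation}
In what follows $\|Z\|_{C^1}\lesssim k^C$, so the last term of \eqref{point} is negligible.

\subsection{The field of a plane wave}

Fock's model equation is
\begin{equation}\label{fock}
iW_X+W_{YY}+YW=0 .
\end{equation}
It has the solution $W^i=e^{i(XY-X^3/3)}$. We consider it for $X\in\R$ and $Y=\zeta T$, $T\ge0$.

\begin{lemma}\label{le:fock}
There is a solution $W^s$ of \eqref{fock} such that $W=W^i+W^s$ vanishes at $T=0$ and the following holds.
\begin{enumerate}
\item[(i)] For every $n$, each derivative of $W^s$ is $O(\langle X\rangle^C\langle T\rangle^{-n})$ for some $C$. For $X\ge1$, each derivative of $W$ is $O(e^{-\lambda X}\langle T\rangle^{-n})$.
\item[(ii)] The function $g(X)=W_Y(X,0)$ is entire, $g(0)\ne0$, and $|g(X)|\asymp e^{-\lambda X}$ for large positive $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $\mathcal H=-\partial_T^2+T$, the equation reads $W_X=-e^{-i\pi/6}\mathcal HW$. Under the Dirichlet condition $\mathcal H$ is self-adjoint with eigenvalues $a_n$, so the corresponding semigroup has norm $e^{-\lambda X}$. Lift the boundary value $-e^{-iX^3/3}$ with the profile $e^{-T}$ and integrate Duhamel's formula from $-\infty$. This gives $W^s$, with all $X$-derivatives polynomially bounded in $L^2(0,\infty)$. The equation turns $X$-derivatives into powers of $\mathcal H$, and these control derivatives in $T$ and powers of $T$. For $X\ge1/2$ the function $W$ decays in $T$ and evolves by the semigroup. This proves (i).

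We have $e^{-iX^3/3}=\int e^{iX\xi}\Ai(\xi)d\xi$ in the sense of tempered distributions. Put $\Ai_+(\xi)=\Ai(e^{2\pi i/3}\xi)$. The Fourier transform in $X$ gives
\[
W^s=-\int e^{iX\xi}\Ai(\xi)\frac{\Ai_+(\xi-Y)}{\Ai_+(\xi)}\,d\xi .
\]
The Wronskian $\Ai\Ai_+'-\Ai'\Ai_+$ equals $e^{-i\pi/6}/2\pi$. Hence $g=\frac{e^{-i\pi/6}}{2\pi}\int e^{iX\xi}\Ai_+(\xi)^{-1}d\xi$. The function $1/\Ai(z)$ decays faster than exponentially in closed subsectors of $\pi/3<|\arg z|<\pi$. Testing against functions in $C_c^\infty(\R)$, we may rotate the contour, and we find
\[
g(X)=e^{-i\pi/3}G(e^{-i\pi/6}X),\qquad G(w)=\frac1{2\pi i}\int_{i\R}\frac{e^{wz}}{\Ai(z)}\,dz .
\]
So $g$ is entire. Moving the contour to the rays $-a+e^{\pm3\pi i/4}[0,\infty)$, $a_1<a<a_2$, shows that the residue at $-a_1$ dominates as $X\to+\infty$.

For $g(0)\neq0$ we use an observation from \cite{BW}. Hadamard's factorization is $\Ai(z)=\Ai(0)e^{cz}\prod(1+z/a_n)e^{-z/a_n}$ with $c$ real. It shows that $\Ai(0)G|_\R$ is the density of $c+\sum(\xi_n-1)/a_n$, where the $\xi_n$ are independent standard exponential random variables. This density is log-concave. If it vanished at a point it would vanish on a half-line, which is impossible since $G$ is entire.
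\end{proof}

We take $\theta=(1,0)$ and $\vp\in[-\pi,\pi]$, so that the shadow is $|\vp|<\pi/2$. Define
\begin{align*}
X_+(\vp)&=\int_{-\pi/2}^\vp(k\rho/2)^{1/3},&S_+(\vp)&=\theta\cdot\gamma(-\pi/2)+\int_{-\pi/2}^\vp\rho,\\
X_-(\vp)&=\int_\vp^{\pi/2}(k\rho/2)^{1/3},&S_-(\vp)&=\theta\cdot\gamma(\pi/2)+\int_\vp^{\pi/2}\rho,
\end{align*}
and $X=\min\{X_+,X_-\}$. In the shadow, $\lambda X$ is the $d$-distance to the illuminated part. On the illuminated part $X\le0$ and $|X|\asymp k^{1/3}|\cos\vp|$. The two creeping waves are
\[
f_\pm=(2k^2)^{1/3}\rho(\mp\pi/2)^{1/6}\rho^{-1/2}e^{ikS_\pm}g(X_\pm).
\]
Let $\Psi(X)=e^{-\lambda X}$ for $X\ge0$ and $\Psi(X)=\langle X\rangle^{N_0}$ for $X\le0$. Here $N_0$ is a sufficiently large absolute constant, so that in particular $|g|+|g'|\lesssim\Psi$.

\begin{proposition}\label{pr:plane}
The normal derivative $f=\partial_\nu u$ of the solution of \eqref{bvp} satisfies
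\begin{align}
f&=2\partial_\nu u^i+O(k^{2/3})\quad\text{where }X\le0,\label{kirch}\\
f&=f_++f_-+O(k^{1/3}\Psi(X))\quad\text{everywhere.}\label{creep}
\end{align}
\end{proposition}

\begin{proof}
We have $f=\partial_\nu u^i+\Lambda b$ with $b=-u^i|_{\partial D}$. We apply Lemma \ref{le:point} with $\eta=k^{2/3}$, for which the error is $\lesssim k^{2/3}\sum B_Ie^{-d(\vp,I)}$.

Let $\ell$ be the arc length and $q=(2k^2/\rho)^{1/3}$, so that $dS_+/d\ell=1$ and $dX_+/d\ell=q^2/2k$. Write $[w]=\sum_{m+n\le2}|(\e\partial_\ell)^m(\e^2\partial_y)^nw|$. Expanding the coefficients in $y$ gives
\begin{equation}\label{parax}
e^{-ikS_+}(\Delta+k^2)(e^{ikS_+}w)=2ikw_\ell+w_{yy}+q^3yw+O(\e^{-2}\langle t/\e^2\rangle^2[w]).
\end{equation}
In particular, the left side is $O(\e^{-4}\langle t/\e^2\rangle^2[w])$. Let $\chi_1(X)$ be smooth, equal to $0$ for $X\le1$ and to $1$ for $X\ge2$. Where $X\ge1$ we have $|u^i|\le e^{-ct/\e^2}$ on $\mathcal C$.

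To prove \eqref{kirch}, take
\[
Z=\chi(t)\Big[-\chi_1(-X)e^{ik(\theta\cdot\gamma-y\cos\vp)}-\chi_1(X)u^i+b_0(\vp)e^{-t/\e^2}\Big],
\]
where $b_0$ is determined by $Z(\cdot,0)=b$ and is supported in $|X|\le2$. The phase $\Theta=\theta\cdot\gamma-y\cos\vp$ satisfies $\nabla\Theta\cdot\nabla\Theta=1+O(t)$ and $\Delta\Theta=O(1)$. Hence $|Pe^{ik\Theta}|\lesssim(k^2t+k)e^{-ct/\e^2}$ where $X\le-1$. For $|X|\le2$ we use \eqref{parax} or its mirror image, and for $X\ge2$ we use $Pu^i=0$. So we can take $B_I\lesssim1$, and \eqref{kirch} follows.

To prove \eqref{creep}, define for a function $V(X,Y)$
\[
\mathcal T_+V=e^{ikS_+}\Big(\frac q{q(-\pi/2)}\Big)^{1/2}\Big(1-\frac{ikq_\ell}{2q}y^2\Big)V(X_+,qy),
\]
and let $\mathcal T_-$ be the mirror image of $\mathcal T_+$. If $V$ solves \eqref{fock}, the terms of order $\e^{-4}$ in \eqref{parax} cancel. At order $\e^{-3}$, the term $2ik\partial_\ell$ produces $ik(q_\ell/q)(V+2YV_Y)$ and $\partial_y^2$ produces its negative. Therefore
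\begin{equation}\label{resid}
|P\mathcal T_\pm V|\lesssim\e^{-2}\langle T\rangle^C\max_{|\alpha|\le2}|\partial^\alpha V| .
\end{equation}
This is the step which uses $p\in C^5$.

Next we compare $u^i$ with $\mathcal T_+W^i$. Measuring $\ell$ from $\vp=-\pi/2$, we have
\[
k\theta\cdot(\gamma+y\nu)=kS_+-X_+^3/3+X_+qy+O(k\ell^4+k\ell^2t),
\]
and this expansion can be differentiated twice. Hence $w=e^{-ikS_+}(u^i-\mathcal T_+W^i)$ satisfies
\begin{equation}\label{match}
[w]\lesssim\e\langle X_+\rangle^C\ \text{ for }t=0,\ X_+\le2,\qquad[w]\lesssim\e\,e^{-ct/\e^2}\ \text{ for }1\le X_+\le2 .
\end{equation}
The same holds at the other grazing point. Let $\chi_0\in C_c^\infty(-\pi,\pi)$ equal $1$ for $|\vp|\le3\pi/4$, and take
\[
Z=\chi(t)\Big[\chi_0\sum_\pm\mathcal T_\pm(W^s+\chi_1W^i)-\chi_1(X)u^i+b_0(\vp)e^{-t/\e^2}\Big].
\]
The condition $Z(\cdot,0)=b$ gives $b_0=0$ where $X\ge2$, and $b_0=(1-\chi_1)(\chi_0\mathcal T_\pm W^i-u^i)|_{t=0}$ where $X_\pm\le2$. On the support of $1-\chi_0$ we have $|X|\gtrsim1/\e$, so any power of $k$ is $O(\e\langle X\rangle^C)$ there. By \eqref{parax}--\eqref{match} and Lemma \ref{le:fock}(i), we can take
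\[
B_I\lesssim\e\langle X\rangle^C\ \text{ if $I$ meets }\{X\le2\},\qquad B_I\lesssim\e^2e^{-\lambda X}\ \text{ otherwise.}
\]
Let $\vp$ be in the shadow. For a cell of the first kind, $d(\vp,I)\ge\lambda X(\vp)+c|X(I)|-C$. There are $O(1/\e)$ cells of the second kind, and for them $\lambda X(I)+d(\vp,I)\ge\lambda X(\vp)-C$. Hence $\sum B_Ie^{-d(\vp,I)}\lesssim\e e^{-\lambda X(\vp)}$. For illuminated $\vp$ the sum is $O(\e\langle X\rangle^C)$. Finally, $\partial_\nu u^i+Z_y(\cdot,0)$ equals $f_++f_-$ where $X\ge2$. By \eqref{match} it differs from $f_++f_-$ by $O(k^{1/3}\langle X\rangle^C)$ elsewhere. This proves \eqref{creep}.
\end{proof}

Define the envelope $A=k^{2/3}e^{-\lambda X}$ for $X\ge0$ and $A=k^{2/3}\langle X\rangle$ for $X\le0$. Then
\begin{equation}\label{env}
|f(\vp)|\lesssim A(\vp)\lesssim A(\vp_0)e^{d(\vp,\vp_0)},\qquad k^{2/3}e^{-Ck^{1/3}}\le A\lesssim k .
\end{equation}
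Comparing \eqref{kirch} and \eqref{creep} for the unit disk, with $X<0$ fixed and $k\to\infty$, gives $|g(X)|=2|X|+O(1)$. Together with Lemma \ref{le:fock}(ii), this yields a constant $X_0$ such that
\begin{equation}\label{glow}
k^{2/3}|g(X)|\asymp A\quad\text{when }|X|\ge X_0 .
\end{equation}

\subsection{The field of a focused wave}

Fix $\vp_0$. Let $x_1,x_2$ be Cartesian coordinates with origin $\gamma(\vp_0)$ and axes $\tau(\vp_0),\nu(\vp_0)$, and let $\ell$ be the signed arc length from this point, $|\vp-\vp_0|\le\pi$. Consider the incident Herglotz wave
\begin{equation}\label{beam}
v^i(x)=\int a(\xi)e^{ik(\xi x_1-\sqrt{1-\xi^2}\,x_2)}d\xi,\qquad\operatorname{supp}a\subset[-1+c_0,1-c_0],\quad|a^{(n)}|\le C_0^{n+1}n!^2 .
\end{equation}
Let $v$ be the normal derivative of its total field on $\partial D$.

\begin{proposition}\label{pr:beam}
Put $v_0=-2ik\int a(\xi)\sqrt{1-\xi^2}\,e^{ik\xi\ell}d\xi$. With constants depending also on $c_0,C_0$,
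\[
|v_0|\lesssim k\,e^{-c(k|\ell|)^{1/2}},\qquad\int_\T|v-v_0|\,e^{d(\vp,\vp_0)}d\vp\lesssim k^{-1/6}.
\]
\end{proposition}

\begin{proof}
If $c_1$ is small, the phase in \eqref{beam} is non-stationary in the sector $|x_2|\le c_1|x_1|$. Integrating by parts about $c(k|x|)^{1/2}$ times and using the Gevrey bounds for $a$, we get there
\begin{equation}\label{gev}
|\partial^\alpha v^i|\le C_\alpha k^{|\alpha|}e^{-c(k|x|)^{1/2}}.
\end{equation}
The bound for $v_0$ is proved in the same way.

We first remove the part of the wave which has passed the focus. Let $\chi_2$ be homogeneous of degree $0$ and smooth away from the origin, equal to $1$ for $x_2\le-c_1|x_1|$ and to $0$ for $x_2\ge-c_1|x_1|/2$. Near the origin $\chi_2$ vanishes outside $\bar D$. So $z=\chi_2v^i$ is smooth in the exterior of $D$. By stationary phase it satisfies the radiation condition, because the incoming part of $v^i$ lies in $x_2>0$. By \eqref{gev}, $(\Delta+k^2)z$ coincides in the exterior with a function $S$ on $\R^2$ whose derivatives are $O(e^{-ck^{1/2}(1+|x|)^{1/2}})$. Thus $z+\Phi*S$ is a radiating solution, and \eqref{rough} gives $\partial_\nu z-\Lambda z=O(e^{-ck^{1/2}})$.

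Let $\chi_3(\ell)$ be a cut-off to a small fixed neighborhood of $\ell=0$. Since $\partial D\subset\{x_2\le0\}$, \eqref{gev} applies to $v^i-z$ on $\partial D$. Therefore
\[
v=\partial_\nu v^i-\Lambda v^i=\chi_3\partial_\nu v^i-\Lambda(\chi_3v^i)+O(e^{-ck^{1/2}}).
\]
Define
\[
V(\ell,y)=\int a(\xi)e^{ik(\xi\ell+\sqrt{1-\xi^2}\,y)}d\xi,\qquad b_0=v^i|_{\partial D}-V(\cdot,0),\qquad\omega=e^{-c(k|\ell|)^{1/2}} .
\]
For $y=\zeta t$, the factor $e^{ik\sqrt{1-\xi^2}y}$ is $O(e^{-ckt})$ in a fixed complex neighborhood of $\operatorname{supp}a$. Hence $|\partial^\alpha V|\lesssim k^{|\alpha|}e^{-ckt}\omega$. The boundary point with arc length $\ell$ is $(\ell,0)+O(\ell^2)$. So on $\operatorname{supp}\chi_3$, after decreasing $c$, \eqref{gev} gives $|b_0^{(n)}|\lesssim k^{n-1}\omega$ for $n\le2$ and $\partial_\nu v^i=-V_y(\ell,0)+O(\omega)$.

Take $Z=\chi(t)\chi_3(\ell)(V+b_0e^{-kt})$. Since $V_{\ell\ell}+V_{yy}+k^2V=0$, we have $|PZ|\lesssim ke^{-ckt}\omega$. Moreover $\omega\lesssim e^{-3d(\vp,\vp_0)}$, because $(k|\ell|)^{1/2}\gtrsim k^{1/2}|\ell|$. Lemma \ref{le:point} with $\eta=k$ and $B_I\lesssim k^{-1}e^{-3d(\vp_0,I)}$ now yields
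\[
|v+2V_y(\ell,0)|\lesssim e^{-2d(\vp,\vp_0)}+k^{-1/6}e^{-d(\vp,\vp_0)} .
\]
As $v_0=-2V_y(\ell,0)$, the weighted integral is $\lesssim\e+k^{-1/6}$.
\end{proof}

\section{Stability estimates for the whole boundary}\label{sec:stab}

Let $k_l+1\le k_h\le\infty$. The set $\K$ of measured wavenumbers is either the interval $[k_l,k_h]$ or, as in \cite{ST}, an equidistant grid in it with step $\Delta k\le1$ containing $k_l$. In the case of a grid we assume $k_lM\le2$. Write $F(p,k)=u^\infty(\cdot,k)\in L^2(\mathbb S^1)$. The worst-case error is
\[
\Omega(\delta,\K)=\sup\Big\{\|p_1-p_2\|_\infty:\ p_1,p_2\in\ad,\ \ \sup_{k\in\K}\|F(p_1,k)-F(p_2,k)\|_{L^2}\le\delta\Big\}.
\]
We denote by $\Omega_2$ the same quantity when the data for both directions $\theta$ and $-\theta$ differ by at most $\delta$. We assume $0<\delta\le1/3$ in the theorems, and recall that $L=\log(1/\delta)$.

\begin{theorem}\label{th:one}
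There is $C=C(s,M,k_l)$ such that $\Omega(\delta,\K)\le C\min\{k_h,L^3\}^{-s}$.
\end{theorem}

\begin{theorem}\label{th:two}
There is $C=C(s,M,k_l)$ such that $\Omega_2(\delta,\K)\le C(\delta+k_h^{-s})$.
\end{theorem}

\subsection{An estimate for the averaged derivative}

A variation $h$ of the support function moves the boundary with normal velocity $h$. The derivative $F'(p,k)h$ is therefore the far field pattern of the radiating solution with boundary value $-hf$, see \cite{Kirsch}. By Green's formula,
\begin{equation}\label{deriv}
F'(p,k)h\,(\hat x)=-\frac{e^{i\pi/4}}{\sqrt{8\pi k}}\int_\T h\,f\,\partial_\nu u(\cdot\,;-\hat x)\,\rho\,d\vp,
\end{equation}
where $u(\cdot\,;-\hat x)$ is the total field for the incident direction $-\hat x$.

In this subsection $m\ge1$, $h\in C^1(\T)$ is real, and $p_\alpha$, $0\le\alpha\le1$, is a continuous path in $\ad$ such that
\begin{equation}\label{hyp}
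\|p_\alpha-p_0\|_{C^2}\le m^{-2},\qquad\Big\|\int_0^1F'(p_\alpha,k)h\,d\alpha\Big\|_{L^2}\le\delta\quad(k\in\K).
\end{equation}
A subscript $\alpha$ refers to the obstacle $p_\alpha$, and quantities without it refer to $p_0$. Let $v_\alpha$ be the normal derivative of the total field of a Herglotz wave which does not depend on $\alpha$ and whose density has $L^2$ norm $\mathcal N$. Then \eqref{deriv} and \eqref{hyp} give
\begin{equation}\label{pair}
\Big|\int_0^1\!\!\int_\T h\,f_\alpha v_\alpha\rho_\alpha\,d\vp\,d\alpha\Big|\lesssim k^{1/2}\mathcal N\delta .
\end{equation}
We first treat the low Fourier modes of $h$.

\begin{lemma}\label{le:low}
For each $n\in\mathbb Z$ and $\epsilon>0$ there are $m_0$ and $C$ such that \eqref{hyp} with $m\ge m_0$ implies $|\int he^{in\vp}d\vp|\le\epsilon\|h\|_\infty+C\delta$.
\end{lemma}

\begin{proof}
Take $k=k_l$ and let $p$ belong to the closure of $\ad$ in $C^4$, which is compact. The zeros of $f$ are isolated. Indeed, after a conformal flattening of the boundary and an odd reflection, $\Re u$ becomes a nontrivial solution of $\Delta w+Vw=0$ with $V$ bounded. The common zeros of $w$ and $\nabla w$ are isolated by \cite{HW}.

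The functions $v$ generated by Herglotz waves are dense in $L^2(\partial D)$, see \cite[Section 3.3]{CK}. So no nonzero bounded function annihilates all the products $fv\rho$, and these are dense in $L^1(\T)$. Choose the Herglotz wave so that $\|fv\rho-e^{in\vp}\|_{L^1}<\epsilon$. This inequality persists for the obstacles in a neighborhood of $p$, and finitely many neighborhoods cover $\ad$. For large $m$ the whole path lies in one of them, and \eqref{pair} gives the claim.
\end{proof}

For the high modes we use a dyadic decomposition. Let $\hat\psi$ be a real function of Gevrey class $2$, supported in $[1/2,2]$, such that $\sum_{j\in2^{\mathbb Z}}\hat\psi(\xi/j)=1$ for $\xi>0$. Put
\[
\psi_j(\sigma)=\frac1{2\pi}\int\hat\psi(\xi/j)e^{i\xi\sigma}d\xi,\qquad h_j=2\Re(h*\psi_j),\qquad j=1,2,4,\dots,
\]
where $h$ is regarded as a periodic function on $\R$. Then $h$ is the sum of its mean value and the $h_j$.

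\begin{lemma}\label{le:high}
There are $\kappa>0$ and $C_1$ with the following property. For each sufficiently large power of two $Q$ there is $C_Q$ such that \eqref{hyp} implies, for $C_Q\le j\le\min\{m,k_h/C_Q\}$,
\[
\|h_j\|_\infty\le C_1Q^{-1/2}\sum_{l=0}^3\|h_{2^lQj}\|_\infty+C_Qj^{-\kappa}\|h\|_\infty+C_Qj^{-1/6}e^{C_Qj^{1/3}}\delta .
\]
If \eqref{hyp} holds for both directions $\pm\theta$, the exponential factor can be omitted.
\end{lemma}

\begin{proof}
Fix $\vp_0$ and write $\sigma=\vp-\vp_0$, $X=X(\vp_0)$, $A=A(\vp_0)$. Choose $k_1,\dots,k_Q\in\K$ such that
\[
n_i:=k_i\rho(\vp_0)=(Q+2i)j+O(1).
\]
Let $k$ be one of the $k_i$ and $n=n_i$. In Steps 1 and 2 the constants in the error terms may depend on $Q$. Thus $k\asymp j$ and $\|p_\alpha-p_0\|_{C^2}\lesssim k^{-2}$. In particular $A_\alpha(\vp_0)\asymp A$. Put $\kappa=1/(6N_0+6)$.

\textit{Step 1: the illumination near $\vp_0$.} We claim that for $|\sigma|\le k^{\kappa-1}$
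\begin{equation}\label{local}
f_\alpha=A_1e^{in'\sigma}+A_2e^{-in'\sigma}+O(k^{-\kappa}A),
\end{equation}
where $A_1,A_2$ and $n'\in[-n,n]$ do not depend on $\alpha$.

If $X\le-k^\kappa$, we use \eqref{kirch} with $A_1=2\partial_\nu u^i(\gamma(\vp_0))$, $A_2=0$ and $n'=-n\sin\vp_0$. Here $|A_1|\asymp A$ and $k^{2/3}\le k^{-\kappa}A$. The phase $k\theta\cdot\gamma_\alpha$ differs from its linearization by $O(k^{2\kappa-1})$, and $k\cos\vp$ varies by $O(k^\kappa)$. This gives \eqref{local}.

If $X>-k^\kappa$, we use \eqref{creep}. When $X=X_+$ we take $A_1=f_+(\vp_0)$, $A_2=f_-(\vp_0)$ and $n'=n$. Otherwise we exchange the signs. The remainder in \eqref{creep} is $O(k^{-1/3+N_0\kappa}A)$. Moreover,
\[
kS_{\pm,\alpha}(\vp)=kS_\pm(\vp_0)\pm n\sigma+O(k^{2\kappa-1}),\qquad X_{\pm,\alpha}(\vp)=X_\pm(\vp_0)+O(k^{\kappa-2/3}).
\]
Since $|g|+|g'|\lesssim\Psi$, we obtain \eqref{local} again.

\textit{Step 2: the test wave.} Let $\iota=1$ if $n'\ge0$ and $\iota=-1$ otherwise. Define the profile $a$ in \eqref{beam} by
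\[
-4\pi i\sqrt{1-\xi^2}\,a(\xi)=\hat\psi\big(\iota(n\xi+n')/j\big).
\]
By the choice of $\iota$, its support has distance at least $1/(7Q)$ from $\pm1$. So \eqref{beam} holds with constants depending only on $Q$, and $\mathcal N\lesssim1$. By construction,
\[
-2in\int a(\xi)\sqrt{1-\xi^2}\,e^{in\xi\sigma}d\xi=e^{-in'\sigma}\psi_j(\iota\sigma).
\]
Relative to the origin $\gamma_\alpha(\vp_0)=\gamma(\vp_0)+O(k^{-2})$, the same wave has the profile $a(\xi)(1+O(1/k))$, which satisfies bounds of the same type. Since $k\ell_\alpha=n\sigma+O(k^{2\kappa-1})$, we get
\[
v_{0,\alpha}\rho_\alpha=e^{-in'\sigma}\psi_j(\iota\sigma)+O(k^{2\kappa})\qquad(|\sigma|\le k^{\kappa-1}).
\]
Outside this interval $v_{0,\alpha}$ and $\psi_j$ are $O(ke^{-c(k|\sigma|)^{1/2}})$. Their integrals there against $e^{d_\alpha(\vp,\vp_0)}$ are smaller than any power of $1/k$. Finally, \eqref{env} and Proposition \ref{pr:beam} give
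\[
\int_\T|f_\alpha||v_\alpha-v_{0,\alpha}|\,d\vp\lesssim k^{-1/6}A .
\]
Inserting these estimates and \eqref{local} into \eqref{pair}, we obtain
\begin{equation}\label{key}
|A_1J+A_2J_i|\le C_Q\big(k^{-\kappa}A\|h\|_\infty+k^{1/2}\delta\big),
\end{equation}
where
\[
J=\int_\R h(\vp_0+\iota\sigma)\psi_j(\sigma)d\sigma,\qquad J_i=\int_\R h(\vp_0+\iota\sigma)\psi_j(\sigma)e^{-2in_i\sigma}d\sigma .
\]
Since $h$ is real, $|h_j(\vp_0)|\le2|J|$.

\textit{Step 3: the choice of the wavenumber.} Now the implicit constants are independent of $Q$. Note that $X$ is proportional to $k^{1/3}$.

Suppose first that $|X|\ge X_0$ at $k_1$. By \eqref{glow}, $|A_1|\gtrsim A\gtrsim|A_2|$ for every $i$. If $X\le-k_i^\kappa$ for some $i$, we choose that $i$, and $A_2=0$. Otherwise $\iota$ is the same for all $i$. The integrals $J_i$ involve only frequencies of $h$ with modulus in $[Qj,8Qj]$. We may therefore replace $h$ in $J_i$ by $H=\sum_{l=0}^3h_{2^lQj}$. Then $J_i=\hat w(2n_i)$ with $w(\sigma)=H(\vp_0+\iota\sigma)\psi_j(\sigma)$. The points $2n_i$ are $j$-separated. Sobolev's inequality on intervals of length $j$ and Plancherel's theorem give
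\[
\sum_{i=1}^Q|J_i|^2\lesssim\int\big(j^{-1}|\hat w|^2+j|\hat w'|^2\big)\lesssim j^{-1}\int(1+j^2\sigma^2)|w|^2d\sigma\lesssim\|H\|_\infty^2 .
\]
So we can choose $i$ with $|J_i|\lesssim Q^{-1/2}\|H\|_\infty$.

Suppose next that $|X|<X_0$ at $k_1$. Since $g$ is entire and $g(0)\ne0$,
\[
\min_{|X|\le X_0}\ \max_{1\le r\le3^{1/3}}|g(rX)|>0 .
\]
The numbers $(k_i/k_1)^{1/3}$ are $O(1/Q)$-dense in $[1,3^{1/3}]$. So for large $Q$ there is $i$ with $|A_1|\gtrsim A$. The other creeping wave has crossed the whole shadow, so $|A_2|\lesssim e^{-ck^{1/3}}A$. Its contribution is absorbed in the right side of \eqref{key}.

In all cases we divide \eqref{key} by $|A_1|\gtrsim A\ge k^{2/3}e^{-Ck^{1/3}}$ and take the supremum over $\vp_0$. With two directions we use, for each $\vp_0$, a direction for which $X\le0$. Then $A\ge k^{2/3}$.
\end{proof}

\begin{proposition}\label{pr:lin}
There is $C$ such that \eqref{hyp} with $C\le m\le k_h/C$ implies
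\[
\|h\|_\infty\le C\sum_{j>m}\|h_j\|_\infty+Ce^{Cm^{1/3}}\delta .
\]
With two opposite directions the exponential factor can be omitted.
\end{proposition}

\begin{proof}
Fix $Q$ such that $4C_1Q^{-1/2}\le1/2$. Then fix a power of two $j_0\ge C_Q$ such that $C_Q\sum_{j\ge j_0}j^{-\kappa}\le1/8$, the sum being dyadic. Put $\Sigma=\sum_{j\ge j_0}\|h_j\|_\infty<\infty$. Summing Lemma \ref{le:high} over $j_0\le j\le m$ gives
\[
\Sigma\le\tfrac12\Sigma+\tfrac18\|h\|_\infty+Ce^{Cm^{1/3}}\delta+\sum_{j>m}\|h_j\|_\infty .
\]
The function $h-\sum_{j\ge j_0}h_j$ involves only the Fourier coefficients of $h$ of order at most $j_0$. By Lemma \ref{le:low} its norm is at most $\frac14\|h\|_\infty+C\delta$ when $m$ is large. Hence $\|h\|_\infty\le\Sigma+\frac14\|h\|_\infty+C\delta$, and the result follows.
\end{proof}

\subsection{Proof of Theorems \ref{th:one} and \ref{th:two}}

Let the data of $p_1,p_2\in\ad$ differ by at most $\delta$, and let $h=p_2-p_1\ne0$. The segment from $p_1$ to $p_2$ lies in $\ad$. By the fundamental theorem of calculus it satisfies the second condition in \eqref{hyp}. Since $\|h\|_{C^s}\le2M$, we have $\sum_{j>m}\|h_j\|_\infty\le C'm^{-s}$. With $C$ from Proposition \ref{pr:lin}, define $m$ by
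\[
\|h\|_\infty=2CC'm^{-s}.
\]
By interpolation $\|h\|_{C^2}\lesssim m^{2-s}$. So there is $\epsilon_0>0$ such that $\|h\|_\infty\le\epsilon_0$ implies $m\ge C$ and the first condition in \eqref{hyp}.

Assume that $\|h\|_\infty\le\epsilon_0$. If $m>k_h/C$, then $\|h\|_\infty\lesssim k_h^{-s}$. Otherwise Proposition \ref{pr:lin} gives
\[
\|h\|_\infty\le2Ce^{Cm^{1/3}}\delta .
\]
Taking logarithms we find $L\lesssim m^{1/3}$, that is, $\|h\|_\infty\lesssim L^{-3s}$. With two directions we find $\|h\|_\infty\le2C\delta$ instead.

It remains to consider $\|h\|_\infty\ge\epsilon_0$. If $\K$ is an interval, the wavenumbers in $[k_l,k_l+1]$ determine the obstacle \cite{Ramm}. If $\K$ is a grid, the wavenumber $k_l$ determines it \cite{CS}, because the obstacles lie in the disk of radius $M$ and $k_lM$ is below the first zero of the Bessel function $J_0$. By compactness of the closure of $\ad$ in $C^4$ and continuity of $F$, we get $\delta\ge\delta_0(s,M,k_l)>0$. Both estimates then follow from $\|h\|_\infty\le2M$. \qed

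\begin{remark}\label{re:sv}
For a constant path, Proposition \ref{pr:lin} gives a multifrequency version of the lower bound for singular values asked for in \cite{ST}. If $p\in\ad$, $h$ is a real trigonometric polynomial of degree at most $m$ and $k_h\ge Cm$, then
\[
\sup_{k\in\K,\ k\le Cm}\|F'(p,k)h\|_{L^2}\ge c\,e^{-Cm^{1/3}}\|h\|_\infty .
\]
\end{remark}

\section{Optimality of the rate}\label{sec:opt}

\subsection{Obstacles with almost the same data}

An oscillating perturbation produces a low frequency signal at second order, and this signal is only polynomially small. We cancel it by comparing the perturbations $h$ and $-h$ of the unit disk. For $\vp_*\in\T$, integers $0\le N\le m$ and a small constant $c_*>0$, put
\[
\Pi(\vp)=\cos^{2N}\Big(\frac{\vp-\vp_*}2\Big),\qquad h=c_*m^{-s}\,\Pi(\vp)\cos m(\vp-\vp_*).
\]
By Bernstein's inequality $\|h\|_{C^s}\lesssim c_*$, so $1\pm h\in\ad$.

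\begin{lemma}\label{le:osc}
For large $m$, for $k_l\le k\le cm$ and for every incident direction,
\[
\|F(1+h,k)-F(1-h,k)\|_{L^2}\lesssim m^C\exp\big(-cm(1+N)^{-1/2}\big).
\]
\end{lemma}

\begin{proof}
For a real $w\in C^2(\T)$ of small norm, we pull the scattering problem for the obstacle $1+w$ back to the annulus $1<|x|<3$ by the map
\[
r\nu\mapsto r\nu+\chi(r-1)(w\nu+w'\tau),
\]
where $\chi$ is extended by zero. On $|x|=3$ we impose the exact Dirichlet-to-Neumann condition. The coefficients of the variational problem are rational functions of $w,w',w''$, and thus make sense for complex $w$. For the norm $(\|\nabla u\|^2+k^2\|u\|^2)^{1/2}$, the form differs from that of the disk by $O(\|w\|_{C^2})$. The inf-sup constant for the disk is at least $c/k$ \cite{CM}. So the problem is solvable for $\|w\|_{C^2}\le c/k$.

Let $\mathcal F(w;\alpha,\beta)$ be the far field in the direction $\nu(\beta)$ for the incident direction $\nu(\alpha)$, computed from the trace on $|x|=3$. It is holomorphic in $w$ on this ball and entire in $\alpha,\beta$. For $|\Im\alpha|,|\Im\beta|\le1$,
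\begin{equation}\label{hol}
|\mathcal F(w;\alpha,\beta)|\lesssim k^Ce^{Ck(|\Im\alpha|+|\Im\beta|)} .
\end{equation}
By rotation invariance, $\mathcal F(w(\cdot+\sigma);\alpha,\beta)=\mathcal F(w;\alpha+\sigma,\beta+\sigma)$ for real $\sigma$.

Fix real $\alpha,\beta$, and consider the $2\pi$-periodic function
\[
\Theta(z)=\mathcal F\big(c_*m^{-s}\Pi(\vp)\cos(m(\vp-\vp_*)+z);\alpha,\beta\big),\qquad z\in\R .
\]
With $\sigma=z/m$, rotation invariance gives
\[
\Theta(z)=\mathcal F\big(c_*m^{-s}\Pi(\vp-\sigma)\cos m(\vp-\vp_*);\alpha+\sigma,\beta+\sigma\big).
\]
Now $|\Pi(\vp-\sigma)|\le e^{N(\Im\sigma)^2/4}$. For $|\Im\sigma|\le\sigma_0:=(1+N)^{-1/2}$, the first argument therefore has $C^2$ norm $O(m^{2-s})$, which is less than $c/k$. So $\Theta$ extends holomorphically to the strip $|\Im z|\le m\sigma_0$, where it is periodic and bounded by $Cm^Ce^{Ck\sigma_0}$. Its $n$-th Fourier coefficient is thus $O(m^Ce^{Ck\sigma_0-|n|m\sigma_0})$. For $k\le cm$ this gives the stated bound for $\Theta(0)-\Theta(\pi)$.
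\end{proof}

\begin{theorem}\label{th:low}
If $k_h\ge L$, then $\Omega(\delta,\K)\ge c\min\{k_h,L^3\}^{-s}$ and $\Omega_2(\delta,\K)\ge ck_h^{-s}$. Moreover, let $\Gamma$ be a closed arc of positive length in the shadow of the unit disk. There are $p_1,p_2\in\ad$, equal to $1$ outside $\Gamma$, such that
\[
\sup_{k\ge k_l}\|F(p_1,k)-F(p_2,k)\|_{L^2}\le\delta,\qquad\|p_1-p_2\|_\infty\ge c_\Gamma L^{-3s}.
\]
\end{theorem}

\begin{proof}
Let $L\le k_h<\infty$. Take $N=0$ and $m=\lceil C_2k_h\rceil$ with $C_2$ large. By Lemma \ref{le:osc}, the data of $1\pm h$ differ by at most $Cm^Ce^{-cm}\le\delta$ for all $k\le k_h$ and all directions. The distance between these obstacles is $2c_*m^{-s}$. Hence $\Omega\ge\Omega_2\ge ck_h^{-s}$.

It remains to prove the last assertion, which also gives $\Omega\ge cL^{-3s}$. Constants may now depend on $\Gamma$. Choose $\vp_*$ in the interior of $\Gamma$, and a smooth $\chi_\Gamma$ supported in $\Gamma$ and equal to $1$ near $\vp_*$. Take $N=\lceil m^{1/3}\rceil$ and $p_{1,2}=1\pm\chi_\Gamma h$, which belong to $\ad$ if $c_*$ is small.

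Let $k\le cm$. We have $\|(1-\chi_\Gamma)h\|_{C^2}\lesssim e^{-cN}$. By \eqref{hol} and Cauchy's estimate, replacing $h$ by $\chi_\Gamma h$ changes the data by $O(m^Ce^{-cN})$. With Lemma \ref{le:osc}, the data of $p_1$ and $p_2$ differ by $O(e^{-cm^{1/3}})$.

Let $k\ge cm$. We integrate \eqref{deriv} along the segment from $p_1$ to $p_2$. By \eqref{env}, all obstacles on this segment satisfy $|f|\lesssim k^{2/3}e^{-ck^{1/3}}$ on $\Gamma$, and $|\partial_\nu u(\cdot\,;-\hat x)|\lesssim k$. So the data again differ by $O(e^{-cm^{1/3}})$.

We choose $m=\lceil C_2L^3\rceil$ with $C_2$ large. Then the difference is at most $\delta$ for every $k\ge k_l$, while $\|p_1-p_2\|_\infty\ge2c_*m^{-s}$.
\end{proof}

\subsection{Discussion on the true shape and the observable shapes}

Theorems \ref{th:one} and \ref{th:low} give
\[
\Omega(\delta,\K)\asymp\min\{k_h,\log^3(1/\delta)\}^{-s}\qquad\text{for }k_h\ge\log(1/\delta).
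\]
A shape in $\ad$ which fits the measurements within $\tilde\delta\ge\delta$ at all wavenumbers in $\K$ lies within $\Omega(2\tilde\delta,\K)$ of the true one, whichever algorithm produced it. Conversely, no algorithm can guarantee an error below $\Omega(\delta,\K)/2$. This lower bound also applies to the star-shaped obstacles of \cite{ST}, since our examples are small perturbations of a disk. For a disk of radius $2$ at $k=8$, which is the scale of the experiments in \cite{ST}, the attenuation factor $e^{-\lambda X}$ at the center of the shadow is about $2\cdot10^{-3}$. The noise in those experiments was $5\%$.

Some questions remain open here. For $k_h$ much smaller than $\log(1/\delta)$, the bound of Theorem \ref{th:one} is valid but we do not claim that it is sharp. The upper bounds use both convexity and the dimension two. We have not determined the exact rate for nonconvex obstacles or in three dimensions.

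\end{document}
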